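# Semi-invariants for string algebras and for tame algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the ring of semi-invariants of every irreducible component of every representation space of a tame algebra, in arbitrary characteristic. It is normal and Cohen–Macaulay, and it is cut out of a normal toric ring by a regular sequence. The associated moduli spaces are products of projective spaces. For string algebras the ring itself is toric, and we give it explicitly. We also prove the conjecture of Kraśkiewicz and Weyman on matching rings for even matchings, disprove it in general, and find the optimal bounds.

## Introduction

Skowroński and Weyman [SW] proved that the rings of semi-invariants of Dynkin and extended Dynkin quivers are complete intersections. For quivers with relations one studies the ring $SI(Z)$ of an irreducible component $Z$ of a representation space. It need not be a complete intersection when the algebra is tame, and it has been described only for particular classes, such as regular modules over concealed-canonical algebras [B1].

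Kraśkiewicz and Weyman [KW] treated the band components of the string algebras $A(n)$. Their main theorem says that $SI(Z)$ is then a polynomial ring over a ring of torus invariants, called a matching ring. They conjectured degree bounds for matching rings, and expected their results to extend to all string algebras. Carroll and Weyman [CW] proved that $SI(Z)$ is a semigroup ring for gentle algebras without oriented cycles. They bounded the degrees of generators and relations by $2d$ and $8d$, where $d=\sum_a\binom{r_a+1}{2}$ and $r_a$ is the generic rank of the arrow $a$. Both papers rely on varieties of complexes.

The moduli spaces attached to the components of a tame algebra are expected to be products of projective spaces; see [CC], which follows a suggestion of Weyman. Results of this kind are known for tame quasi-tilted [B2], special biserial [CCKW] and clannish [Gi] algebras. For a general tame algebra the decomposition theorem of Chindris and Kinser [CK] leaves normality open.

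In this paper we treat all tame algebras and all components, in any characteristic. We show that $SI(Z)$ is normal and Cohen–Macaulay, and is the quotient of a normal semigroup ring by a regular sequence (Theorem A). The statement on moduli spaces follows. In place of varieties of complexes we use the generic decomposition of projective presentations, so we need no information on the singularities of $Z$.

For every string algebra, with oriented cycles and relations of any length allowed, we show that $SI(Z)$ is a polynomial ring over an explicit ring of torus invariants (Theorem C). Its generators and relations have degrees at most $2d$ and $4d$ (Theorem D). These bounds come from Theorem B, which also settles the conjecture of [KW]. The conjecture holds for even matchings, which include all those arising from $A(n)$. In general its constants $1$ and $2$ must be replaced by $2$ and $4$.

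## § 1. Determinantal semi-invariants and generic decompositions

Let $K$ be an algebraically closed field and $A=KQ/I$ a finite dimensional algebra. A *component* is an irreducible component of some $Rep(A,\beta)$, with its reduced structure. We write $Z'\oplus Z''$ for the closure of the set of modules isomorphic to $M'\oplus M''$ with $M'\in Z'$, $M''\in Z''$.

For a weight $\theta\in\mathbb Z^{Q_0}$ put $\theta(M)=\sum_x\theta_x\dim M_x$. A rational function $f$ on $Z$ has weight $\theta$ if $f(gM)=\prod_x\det(g_x)^{-\theta_x}f(M)$ for $g\in GL(\beta)$. If $\beta$ is sincere, then $SI(Z)=K[Z]^{SL(\beta)}$ is the direct sum of its weight spaces $SI(Z)_\theta$.

A module $M$ is *$\theta$-semistable* if $\theta(M)=0$ and $\theta(N)\le0$ for all submodules $N$. These modules form an abelian category closed under extensions, whose simple objects are called *$\theta$-stable*. By [K], $M$ is $\theta$-semistable if and only if some semi-invariant of $Q$ of weight $n\theta$, $n\geq1$, does not vanish at $M$.

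A *presentation* is a map $p:P^1\to P^0$ of projective modules. Its cokernel is denoted by $V_p$, and its weight is defined by $\theta(M)=\dim\mathrm{Hom}(P^0,M)-\dim\mathrm{Hom}(P^1,M)$. Put
$$c^p(M)=\det\mathrm{Hom}(p,M),$$
with $c^p(M)=0$ if $\theta(M)\ne0$. This is a semi-invariant of weight $\theta$. If $\theta(M)=0$, it vanishes exactly when $\mathrm{Hom}(V_p,M)\neq0$. Up to sign it is multiplicative with respect to direct sums, both in $p$ and in $M$. An automorphism of $P^0$ or $P^1$ multiplies it by a scalar depending only on the dimension vector of $M$.

Let $P(\theta)=\mathrm{Hom}(P^1,P^0)$ be the space of presentations of weight $\theta$ in which $P^0$ and $P^1$ have no common summand. Let $D(Z)_\theta$ be the span of the functions $c^p|_Z$ with $p\in P(\theta)$. Any dense set of $p$ gives the same span.

For any quiver and in any characteristic, the semi-invariants on $Rep(Q,\beta)$ are spanned by the determinants attached to presentations over $KQ$ ([DZ], see also [DW]). A general map between two projective $A$-modules is the direct sum of an isomorphism and an element of some $P(\theta)$. So, for sincere $\beta$, the ring $D(Z)=\bigoplus_\theta D(Z)_\theta$ is the image of $SI(Q,\beta)$ in $K[Z]$. By geometric reductivity of $SL(\beta)$, it is finitely generated and $SI(Z)$ is integral over it.

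A weight $\theta$ is *indecomposable* if the general element of $P(\theta)$ is indecomposable. Let $e(\theta,\eta)$ be the dimension of the cokernel of $\mathrm{Hom}(p,V_q)$ for general $(p,q)\in P(\theta)\times P(\eta)$. We use tameness only through the following result, in the form given in [PY, §§2–3]. Part a) is due to Derksen and Fei [DF]. Part b) is due to Geiß, Labardini-Fragoso and Schröer [GLS], and rests on [CB].

**Proposition 1.** *Let $A$ be tame.*

*a) Every weight is, uniquely up to order, a sum $\theta=\theta_1+\dots+\theta_n$ of indecomposable weights with $e(\theta_i,\theta_j)=0$ for $i\ne j$. A general element of $P(\theta)$ is isomorphic to a direct sum of general elements of the $P(\theta_i)$.*

*b) An indecomposable weight $\delta$ satisfies $e(\delta,\delta)=0$ and is of one of two kinds. Either it is* rigid*: the general elements of $P(\delta)$ are isomorphic. Or it is* homogeneous*: the elements $p$ of a dense open set $\Omega_\delta\subset P(\delta)$ are minimal presentations of a one-parameter family of bricks $V_p\cong\tau V_p$, whose orbits form a dense subset of a component $Z_\delta$.*

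We call a) the *generic decomposition* of $\theta$. That of $n\theta$ is obtained by repeating it $n$ times. This has the following known consequence (compare [AI], [F]).

**Lemma 1.** *If $A$ is tame, then $M$ is $\theta$-semistable if and only if $c^p(M)\ne0$ for general $p\in P(\theta)$.*

*Proof.* Semistability means that $c^q(M)\neq0$ for some $n\geq 1$ and general $q\in P(n\theta)$. Such a $q$ is a direct sum of $n$ elements of $P(\theta)$. ∎

## § 2. The homogeneous weights

Let $A$ be tame and let $\delta$ be homogeneous. We may assume that $\Omega=\Omega_\delta$ is stable under the connected group $G=\mathrm{Aut}\,P^1\times\mathrm{Aut}\,P^0$. For $p\in\Omega$ the cokernel of $\mathrm{Hom}(p,M)$ is dual to $\mathrm{Hom}(M,\tau V_p)$, so
$$\delta(M)=\dim\mathrm{Hom}(V_p,M)-\dim\mathrm{Hom}(M,V_p).$$
Since $V_p$ is a brick, it follows that $V_p$ is $\delta$-stable, as observed in [CKW]. Therefore, for $p,q\in\Omega$,
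$$c^p(V_q)=0\iff V_p\cong V_q\iff p\in Gq.\tag{1}$$

**Proposition 2.** *There are polynomials $h,a_0,a_1$ on $P(\delta)$, with $h$ nowhere zero on $\Omega$, and $b_0,b_1\in D(Z_\delta)_\delta$, such that*
$$c^p(B)=h(p)\big(a_1(p)b_0(B)-a_0(p)b_1(B)\big)\qquad(B\in Z_\delta).\tag{2}$$
*The function $\lambda=b_1/b_0$ has nonzero differential and separates the isomorphism classes of the $V_p$, $p\in\Omega$. Moreover $\lambda(V_p)=a_1(p)/a_0(p)$ in $\mathbb P^1$.*

*Proof.* Let $B=V_q$ with $q\in\Omega$, and consider the polynomial $f_B(p)=c^p(B)$. The map $\mathrm{Hom}(q,B)$ has corank one, and its kernel is spanned by the surjection $\pi:P^0\to B$. So the derivative of $f_B$ at $q$ in a direction $q'$ vanishes exactly when $\pi q'$ lies in the image of $\mathrm{Hom}(q,B)$. Since $P^1$ is projective, every map $P^1\to B$ has the form $\pi q'$. Hence $df_B(q)\neq0$.

By (1), $f_B$ is therefore the product of an irreducible equation $g_B$ of $\overline{Gq}$ and a polynomial without zeros on $\Omega$. The complement of $\Omega$ contains only finitely many prime divisors, and the order of $f_B$ along each is constant for general $B$. Thus $f_B=hg_B$ for general $B$, with $h$ fixed.

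The $f_B$ are $G$-semi-invariants with a common character, hence so are the $g_B$. In particular the $g_B$ have the same degree. Fix two non-isomorphic general modules $B',B''$. For general $B=V_q$, some nonzero combination of $g_{B'}$ and $g_{B''}$ vanishes at $q$. It then vanishes on $Gq$, so it is a scalar multiple of $g_B$. Hence the $f_B$ span a space of dimension two, which gives (2).

By (1), neither $(a_0,a_1)$ at $p\in\Omega$ nor $(b_0,b_1)$ at $V_p$ is zero, and (1) and (2) give the assertions about the values of $\lambda$. For general $B=V_q$, the function $a_1/a_0-\lambda(B)$ has a simple zero along $Gq$. Locally on $\Omega$, the assignment $p\mapsto V_p$ is given by a morphism to $Z_\delta$. Hence $d\lambda\ne0$. ∎

**Lemma 2.** *Let $p\in\Omega$, and let $M$ be $\delta$-semistable with $c^p(M)=0$. Then $M$ has a direct summand lying in $Z_\delta^{\oplus j}$ for some $j\ge1$. If $M$ is a brick, then $M\cong V_p$.*

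*Proof.* Put $V=V_p$. Since $V\cong\tau V$, the Auslander–Reiten formulas give $\dim\mathrm{Ext}^1(V,V)\le1$, and $\mathrm{Ext}^1(V,S)=\mathrm{Ext}^1(S,V)=0$ for every $\delta$-stable $S\not\cong V$. As $\mathrm{Hom}(V,M)\ne0$, the module $M$ has an indecomposable summand all of whose stable factors are $V$. The modules with all factors $V$ form a uniserial category, with at most one indecomposable of each length [Ga].

We construct these indecomposables. Take a general line $p_t$ with $p_0=p$. Near $t=0$ the cokernels form a family $\mathcal V$, free over a localization of $K[t]$. By Proposition 2, the functions $c^p(V_{p_t})$ and $c^{p_t}(V)$ differ by a unit at $t=0$, so both have a simple zero there. The Smith form of $\mathrm{Hom}(p,\mathcal V)$ at $t=0$ is thus $\mathrm{diag}(1,\dots,1,t)$.

Consequently $\mathrm{Hom}(V,\mathcal V/t^j\mathcal V)$ has dimension one, and $\mathcal V/t^j\mathcal V$ is the indecomposable of length $j$. It is a limit of the modules $\mathcal V/\prod_{i=1}^j(t-t_i)\mathcal V\cong\bigoplus_i V_{p_{t_i}}$ with distinct $t_i$, so it lies in $Z_\delta^{\oplus j}$. For $j>1$ it has the nonzero nilpotent endomorphism $t$. ∎

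**Proposition 3.** *Let $Z$ be a component whose general module is $\delta$-semistable. Then $Z=Z_\delta\oplus Z'$ for some component $Z'$, or $\dim D(Z)_\delta=1$.*

*Proof.* Consider the $\delta$-semistable $M\in Z$ such that $c^p(M)=0$ for some $p\in\Omega$. By Lemma 2 they lie in a finite union of irreducible closed sets $Z_\delta\oplus Z'$. If they are dense in $Z$, then the component $Z$ is one of these sets.

Otherwise, for general $M$ the polynomial $p\mapsto c^p(M)$ has no zeros on $\Omega$. As in the proof of Proposition 2, it is then a scalar multiple of a fixed polynomial. So the functions $c^p|_Z$ are proportional. ∎

## § 3. The rings of semi-invariants for tame algebras

Let $A$ be tame and let $Z\subset Rep(A,\beta)$ be a component. After deleting vertices we assume that $\beta$ is sincere. Let $\Lambda$ be the semigroup of weights for which the general module of $Z$ is semistable. It is the set of lattice points of a rational polyhedral cone. The cone contains no line, since a weight vanishing on all submodules of a sincere module is zero. By Lemma 1, $\theta\in\Lambda$ if and only if $D(Z)_\theta\neq0$.

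Write
$$Z=Z_{\delta_1}^{\oplus m_1}\oplus\dots\oplus Z_{\delta_s}^{\oplus m_s}\oplus Z',$$
where the $\delta_i$ are distinct homogeneous weights in $\Lambda$, all $m_i\ge1$, and $Z'$ is a component with minimal dimension vector. Let $X=\prod_i Z_{\delta_i}^{m_i}\times Z'$, embedded in $Z$ by block diagonal matrices. A function of given weight is determined by its restriction to $X$. Let $\lambda_{il}$, $1\le l\le m_i$, be the function of Proposition 2 on the $l$-th factor $Z_{\delta_i}$.

Let $\delta\in\Lambda$ be homogeneous. By Proposition 3, $D(Z')_\delta$ has dimension one, and so has $D(Z_{\delta_i})_\delta$ if $\delta\ne\delta_i$. Multiplicativity of $c^p$ now shows that $\dim D(Z)_\delta=1$ if $\delta$ is none of the $\delta_i$. The same clearly holds for rigid $\delta\in\Lambda$.

It also shows, by (2), that $W_i=D(Z)_{\delta_i}$ is spanned by functions $z_i(\mu)$, $\mu\in K$, with
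$$z_i(\mu)|_X=u_i\prod_{l=1}^{m_i}(\mu-\lambda_{il}).$$
Here $u_i\neq0$ is a product of functions on the single factors of $X$. So $W_i$ has a basis $w_{i0},\dots,w_{im_i}$ with $w_{ij}|_X=u_i\,\sigma_j(\lambda_{i1},\dots,\lambda_{im_i})$, where $\sigma_j$ is the elementary symmetric function. Put $z_i(\infty)=w_{i0}$. Any $m_i+1$ of the $z_i(\mu)$, $\mu\in\mathbb P^1$, form a basis of $W_i$.

For $\theta\in\Lambda$ let $k_i(\theta)$ be the multiplicity of $\delta_i$ in the generic decomposition of $\theta$. All summands of this decomposition lie in $\Lambda$. Let $\Lambda_0\subset\Lambda$ be the set where all $k_i$ vanish. For $\eta\in\Lambda_0$ the space $D(Z)_\eta$ is spanned by a single determinant $\rho_\eta$. In general,
$$D(Z)_\theta=\rho_\eta\prod_iW_i^{k_i(\theta)},\qquad\text{where }\ \eta=\theta-\sum_ik_i(\theta)\delta_i\in\Lambda_0.\tag{3}$$

**Lemma 3.** *A rational function $f$ of weight $\theta$ on $Z$ which is integral over $D(Z)$ lies in $D(Z)$.*

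*Proof.* Let $f\neq0$. There is an equation $f^n+\alpha_1f^{n-1}+\dots+\alpha_n=0$ with $\alpha_\nu\in D(Z)_{\nu\theta}$. Some $\alpha_\nu$ is nonzero, so $\theta\in\Lambda$. With the notation of (3), put
$$g=f\Big/\Big(\rho_\eta\prod_iw_{i0}^{k_i(\theta)}\Big),\qquad y_{ij}=w_{ij}/w_{i0}\quad(j\geq1).$$
The $y_{ij}$ are algebraically independent. By (3) for the weights $\nu\theta$, the invariant function $g$ satisfies a monic equation over $K[y]$ whose $\nu$-th coefficient has degree at most $\nu k_i(\theta)$ in $y_{i1},\dots,y_{im_i}$.

By Proposition 2, the map given by the $\lambda_{il}$ on a suitable dense open subset of $X$ is dominant and separable. Its fibres are products of orbits with $Z'$, so they are irreducible. Hence the field generated by the $\lambda_{il}$ is algebraically closed in $K(X)$, and contains $g|_X$. Permutations of the factors $Z_{\delta_i}$ are induced by $GL(\beta)$, so $g|_X$ is symmetric and $g\in K(y)$.

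The monic equation now shows that $g\in K[y]$, with degree at most $k_i(\theta)$ in the $i$-th group of variables. By (3), $f\in D(Z)_\theta$. ∎

We can now state the main result.

**Theorem A.** *Let $A$ be a tame algebra over an algebraically closed field, and let $Z$ be any component.*

*a) $SI(Z)=D(Z)$. The $w_{ij}$ are algebraically independent, and $SI(Z)$ is a free module over $R=K[w_{ij}]$ with basis $\{\rho_\eta:\eta\in\Lambda_0\}$. In particular*
$$\dim SI(Z)_\theta=\prod_{i=1}^s\binom{k_i(\theta)+m_i}{m_i}\qquad(\theta\in\Lambda).$$

*b) $SI(Z)$ is normal and Cohen–Macaulay, and has rational singularities if $\mathrm{char}\,K=0$. Its quotient by a suitable regular sequence of length $\sum m_i$ is $K[\Lambda]$. It is Gorenstein, respectively a complete intersection, if and only if $K[\Lambda]$ is.*

*c) There is a normal affine semigroup $\Sigma$ such that $SI(Z)$ is the quotient of $K[\Sigma]$ by a regular sequence. Each member of the sequence is a linear combination of $m_i+2$ monomials of weight $\delta_i$, for some $i$.*

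*Proof.* a) The equality follows from Lemma 3. Let $\eta\in\Lambda$, and let $q\in P(\eta)$ and $p\in P(\delta_i)$ be general. Then $V_p$ is $\eta$-semistable, so $\mathrm{Hom}(q,V_p)$ is bijective. This gives $e(\eta,\delta_i)=0$. It also gives $\mathrm{Hom}(V_q,\tau V_p)=\mathrm{Hom}(V_q,V_p)=0$, that is, $e(\delta_i,\eta)=0$.

By the uniqueness in Proposition 1, the map $(\eta,k)\mapsto\eta+\sum k_i\delta_i$ is therefore a bijection $\Lambda_0\times\mathbb N^s\to\Lambda$. The assertion follows from (3) and the algebraic independence of the $y_{ij}$.

b) The normalization of a graded domain is graded, so Lemma 3 gives normality. Choose $M\in Z$ at which no member of a finite set of homogeneous generators vanishes. Sending $f\in SI(Z)_\theta$ to $f(M)\chi^\theta$, where $\chi^\theta$ is the monomial of $\theta$, defines a surjection $SI(Z)\to K[\Lambda]$. Its kernel contains a hyperplane in each $W_i$. By a), bases of these hyperplanes form a regular sequence, and the quotient by them has one-dimensional weight spaces. So this quotient is $K[\Lambda]$.

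The ring $K[\Lambda]$ is Cohen–Macaulay [Ho], and has rational singularities in characteristic zero. Both properties lift from a quotient by a regular sequence, the second by [E]. The Gorenstein and complete intersection properties pass in both directions. These local statements apply globally because a linear form positive on $\Lambda\setminus0$ gives a positive grading.

c) We claim that every nonzero $c^p|_Z$ is, up to a scalar, some $\rho_\eta$ times a product of functions $z_i(\mu)$, $\mu\in\mathbb P^1$. Indeed, divide it by $\rho_\eta\prod w_{i0}^{k_i}$ as in Lemma 3. On $X$ the quotient is a symmetric polynomial of degree at most $k_i$ in each $\lambda_{il}$. It is also a product of functions on the single factors of $X$. So it is proportional to $\prod_{i,l}F_i(\lambda_{il})$ with $\deg F_i\le k_i$. Factoring the $F_i$ proves the claim.

Choose finitely many $\rho_\eta$ which generate $SI(Z)$ together with the $W_i$. The Laurent monomials of weight zero in these $\rho_\eta$ and the $w_{i0}$ form a finitely generated group. By the claim, they are scalar multiples of Laurent monomials in the $z_i(\mu)/w_{i0}$, with $\mu$ in finite sets $S_i\subset\mathbb P^1$. Enlarge $S_i$ so that $\infty\in S_i$ and $|S_i|>m_i$.

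Let $L\subset K(Z)^*/K^*$ be generated by the chosen $\rho_\eta$ and the $z_i(\mu)$, $\mu\in S_i$. This group is free abelian. We lift it to $K(Z)^*$ and rescale our functions accordingly. Put $\Sigma=L\cap SI(Z)$. By normality, $\Sigma$ is defined in $L$ by the non-negativity of finitely many divisorial valuations. So it is a normal affine semigroup.

As $\Sigma$ spans $SI(Z)$, it contains every $\rho_\eta$, $\eta\in\Lambda_0$, after rescaling. The elements of weight zero in $L$ are the Laurent monomials in the $z_i(\mu)/w_{i0}$, and the $z_i(\mu)$ are pairwise non-proportional linear forms in $R$. By a), each element of $\Sigma$ is therefore uniquely a product of one $\rho_\eta$ and a monomial in the $z_i(\mu)$, $\mu\in S_i$.

Thus $K[\Sigma]$ is free, with basis $\{\rho_\eta\}$, over the polynomial ring $R'$ in the symbols $z_i(\mu)$, and $SI(Z)=K[\Sigma]\otimes_{R'}R$. The kernel of $R'\to R$ is generated by independent linear forms, which express the remaining $z_i(\mu)$ through $m_i+1$ of them. By freeness these forms are a regular sequence in $K[\Sigma]$. ∎

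**Corollary 1.** *For every component $Z$ of a tame algebra and every $\theta\in\Lambda$, the moduli space of $\theta$-semistable modules in $Z$ is*
$$\mathrm{Proj}\bigoplus_{n\ge0}SI(Z)_{n\theta}\cong\prod_{i:\ k_i(\theta)>0}\mathbb P^{m_i}.$$

*Proof.* By Theorem A the graded ring is $\bigoplus_n\bigotimes_i\mathrm{Sym}^{nk_i(\theta)}W_i$. ∎

It is not enough to assume that the bricks occur in one-parameter families.

**Example 1.** Let $\mathrm{char}\,K=0$, let $H$ be the Kronecker algebra with arrows $a,b$, and let $A=H\otimes K[\epsilon]/(\epsilon^2)$. Every brick is killed by $\epsilon$, so it is an $H$-module. In dimension $(3,3)$, the modules on which $\epsilon$ has rank one at both vertices form an irreducible open set. Let $Z$ be its closure.

On this set $c^p(M)$ is the product of the determinants on $\epsilon M$ and $M/\epsilon M$, so it does not change when we put $\epsilon=0$ in $p$. Hence $SI(Z)$ is generated by the Kronecker semi-invariants, the coefficients of the cubic $\det(xa+yb)$. The filtration $\mathrm{im}\,\epsilon\subset\ker\epsilon\subset M$ shows that the cubics which occur are those with a repeated factor. So $SI(Z)$ is the coordinate ring of the discriminant hypersurface. It is singular in codimension one, and neither it nor the moduli space is normal.

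## § 4. The matching systems and their relations

**Definition 1.** A *matching system* is a finite set of variables and of equations. Each side of an equation is a sum of variables, and each variable occurs at most twice in the whole system. The system is *oriented* if no variable occurs twice on left sides or twice on right sides.

Let $U$ be the semigroup of solutions in non-negative integers. The *load* of $u\in U$ at an equation is the common value of its two sides. The *height* of $u$ is the maximum of its loads and its coordinates. The ring $K[U]$ is a ring of torus invariants, minimally generated by the indecomposable solutions.

The bound for generators below is essentially that of [CW]. In the oriented case it is the familiar decomposition of a circulation into simple cycles; relations among such cycles are studied, for a different grading, in [DJ]. Our proof uses the standard picture of a solution as a family of curves on a train track.

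**Theorem B.** *The minimal generators of $K[U]$ have height at most $2$, and the ideal of relations is generated in multidegrees of height at most $4$. For an oriented system the bounds are $1$ and $2$.*

*Proof.* Variables occurring in no equation are polynomial generators, and we discard them. It then suffices to bound the load $\ell$ of $u$ at a fixed equation $E$.

For each variable $e$ take $u_e$ segments. Attach one end of each segment to each occurrence of $e$, leaving any other end free. At every equation other than $E$, glue the left ends to the right ends by some bijection. We call this choice a *gluing*, and the resulting paths and circles its *pieces*.

The *left mass* and *right mass* of a set of pieces count its ends on the two sides of $E$. The *defect* of a piece is its left mass minus its right mass, so it is $0$, $\pm1$ or $\pm2$. A nonempty set of pieces is *balanced* if its masses are equal. Its segments then form a solution. We have the following observation.

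$(*)$ A set of pieces contains a balanced subset of load at most $2$ if it contains a piece of defect $0$, or pieces of defects $1$ and $-1$, or if both its masses are at least $2$.

In the last case we may assume there is no piece of defect $0$, and then we can select mass exactly $2$ on each side. So minimal balanced sets have load at most $2$, which proves the bound for generators.

Consider the factorizations of $u$ into indecomposable solutions, with the equivalence relation generated by having a common factor. If all factorizations are equivalent, the relations of multidegree $u$ follow from lower ones. We prove that this is so when $\ell\ge5$.

For a proper balanced set $\mathcal A$, the factorizations refining $u=u_{\mathcal A}+(u-u_{\mathcal A})$ lie in one class $[\mathcal A]$, which depends only on the solution $u_{\mathcal A}$. Disjoint balanced sets have the same class. Every factorization lies in the class of a minimal balanced set of some gluing, since we can glue each factor separately. Two things remain to be checked.

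*All minimal balanced sets of one gluing have the same class.* Let $\mathcal A\ne\mathcal B$ be two of them with a common piece. By minimality this piece has nonzero defect, say positive. The complement $\mathcal C$ of $\mathcal A\cup\mathcal B$ has left mass at least $\ell-3\ge2$ and right mass at least $\ell-4\ge1$. If $\mathcal C$ contains a balanced set, we are done.

Otherwise, by $(*)$, $\mathcal C$ has right mass $1$ and no piece of defect $0$ or $1$. Then $\ell=5$, and the sets $\mathcal A^-,\mathcal B^-$ of pieces of negative defect are disjoint and have mass $2$ each. It follows that $\mathcal C$ consists of a piece $P$ of defect $2$ and a piece $P'$ of defect $-1$. So $\mathcal A\cup\mathcal B$ has left mass $3$ and contains a piece $P''$ of defect $1$. In the sequence of balanced sets
$$\mathcal A,\quad\{P\}\cup\mathcal B^-,\quad\{P',P''\},\quad\{P\}\cup\mathcal A^-,\quad\mathcal B$$
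consecutive terms are disjoint. Hence $[\mathcal A]=[\mathcal B]$.

*This class does not depend on the gluing.* Any two gluings are connected by transpositions in the bijections, and a transposition changes at most two pieces. The unchanged pieces have total mass at least $2\ell-4$, and mass at most $\ell$ on each side. Either both masses are at least $2$, or they are $1$ and $5$. In the second case both are odd, so there is a piece of defect $0$ or there are pieces of defects $1$ and $-1$. By $(*)$, the two gluings share a minimal balanced set.

In an oriented system, a piece has at most one left end and one right end at $E$. So every set with both masses positive contains a balanced subset of load at most $1$. This gives the bound for generators. If $\ell\ge3$, both masses remain positive after removing two minimal balanced sets, or two pieces. The two checks above are then immediate. ∎

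We recall the matching rings of [KW]. Put $x_i=u_i+u_{i+1}$ and $y_i=v_i+v_{i+1}$ for $1\le i<n$. A *symmetric matching* $\Theta$ is a fixed-point-free involution of these $2n-2$ symbols which commutes with $x_i\leftrightarrow y_i$. The ring $S(\Theta)$ is $K[U]$ for the system equating each symbol with its partner. The matching is *even* if $i-j$ is odd whenever $\Theta(x_i)=x_j$, and even whenever $\Theta(x_i)=y_j$. The conjecture in [KW, §4] states that for every symmetric matching the generators have $u_i,v_i\le1$ and the relations have $u_i,v_i\le2$.

**Corollary 2.** *The conjecture holds for even matchings. For arbitrary symmetric matchings it holds with the bounds $2$ and $4$, and neither bound can be lowered.*

*Proof.* Let $\Theta$ be even. Write $x_i$ on the left for even $i$ and on the right for odd $i$, and do the opposite with $y_i$. This gives an oriented system. So the upper bounds follow from Theorem B. Example 2 shows that $2$ and $4$ are attained. ∎

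**Example 2.** Let $n=13$. Match
$$x_1\leftrightarrow x_3,\quad x_2\leftrightarrow x_6,\quad x_4\leftrightarrow x_{10},\quad x_5\leftrightarrow x_8,\quad x_7\leftrightarrow x_{11},\quad x_9\leftrightarrow x_{12},$$
and match the $y_i$ in the same way. On the face where $u_2,u_5,u_9,u_{13}$ and all $v_i$ vanish, the equations become
$$u_6+u_7=u_{10}+u_{11}=u_3=u_4,\qquad u_8=u_6,\qquad u_{12}=u_{10},\qquad u_1=2u_3.$$
This face has four generators, each with $u_1=2$, and one quadratic relation, with $u_1=4$. Minimal generators and relations of a face remain minimal in the whole semigroup.

## § 5. The rings of semi-invariants for string algebras

Let $A$ be any finite dimensional string algebra. It is tame, and its indecomposable modules are the string and band modules [BR]. As in [BR], the ends of arrows at each vertex can be divided between two *sides*, $+$ and $-$. Each side contains at most one head and one tail, and a path of length two which enters and leaves on the same side is zero in $A$.

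We view a string or a primitive band as a quiver, whose underlying graph is a path or a cycle, together with a map $\pi$ to $Q$. We call its arrows *edges*. Each of its vertices carries at most one edge on each side.

Let $\Gamma$ be a disjoint union of strings and bands. For $t\in K^{\Gamma_1}$ let $M_t$ be the module with basis $\Gamma_0$ in which $\pi(e)$ sends the tail of $e$ to $t_e$ times its head. A band module with a Jordan block is a limit of band modules with diagonalizable matrices, and there are finitely many $\Gamma$ in each dimension. Hence every component $Z$ is the closure of $GL(\beta)\cdot\{M_t\}$ for some $\Gamma$. We fix $Z$ and $\Gamma$, with $\beta$ sincere.

**Definition 2.** A *flow of weight $\theta$* is a map $\varphi:\Gamma_1\to\mathbb N$ such that at every vertex $v$ the outflow minus the inflow equals $\theta_{\pi(v)}$. Let $T_\theta\subset K[t]$ be the space of linear combinations of the corresponding monomials $t^\varphi$ which are invariant under permutations of isomorphic connected components of $\Gamma$.

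The monomials $t^\varphi$, for all weights, span the invariants of the diagonal torus of $SL(\beta)$ on $K^{\Gamma_1}$. A string carries at most one flow of weight $\theta$. On a band $B$ fix a direction, the same for all its copies, and put $\gamma(e)=\pm1$ according to the direction of $e$. The flows of weight $\theta$ on $B$, if there are any, are
$$\varphi_0+j\gamma,\qquad0\le j\le k_B(\theta).$$
The function $\lambda=t^\gamma$ is the parameter of the band module $B(\lambda)$.

The next lemma reduces submodules to coordinate submodules. Related reductions, using torus actions, appear in [CI] and [Ha].

**Lemma 4.** *Let $\varphi$ be a flow of weight $\theta$ on a string or band, and let $t^\varphi\ne0$. Then $M_t$ is $\theta$-semistable. If $\varphi$ is nowhere zero, then $M_t$ is $\theta$-stable.*

*Proof.* The free group on $Q_1$ has a total order invariant under left and right multiplication. On a string, label each vertex $v$ by the word read from a fixed end to $v$. On a band, label it by the word read once around the cycle from $v$. The labels are distinct, because the words are reduced and bands are primitive. An edge over $a$ changes the label $g$ to $ag$, respectively $aga^{-1}$. So the basis of $M_t$ has a total order preserved by the partial map of each arrow.

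For a submodule $N$, let $L$ be the set of leading basis vectors of nonzero elements of the spaces $N_x$. It has $\dim N_x$ elements over $x$, and no edge with $t_e\ne0$ leaves it. Summing the flow condition over $L$, we see that $-\theta(N)$ is the total flow entering $L$. Both assertions follow. ∎

Let $\Phi_0$ be the semigroup of flows, of all weights, which agree on isomorphic connected components of $\Gamma$. Then $K[\Phi_0]$ is the ring of torus invariants for the graph containing one copy of each of them.

**Theorem C.** *Let $A$ be any string algebra and $Z$ any component.*

*a) Restriction to $\{M_t\}$ is an isomorphism $SI(Z)\to\bigoplus_\theta T_\theta$.*

*b) $SI(Z)$ is a polynomial ring over $K[\Phi_0]$ in $\sum(m_B-1)$ variables. Here $m_B$ is the multiplicity of $B$ in $\Gamma$, and the sum is over the distinct bands $B$ with $k_B(\theta)>0$ for some $\theta\in\Lambda$.*

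*Proof.* a) Restriction is injective on $SI(Z)_\theta$, and the torus action shows that only flows of weight $\theta$ occur in the image. Exchanging two isomorphic connected components of dimension vector $\alpha$ multiplies a semi-invariant by $(-1)^{\theta(\alpha)}$. But $\theta(\alpha)=0$ if a flow exists. So the image lies in $T_\theta$.

Assume $T_\theta\ne0$, and let $p\in P(\theta)$ be general. By Lemmas 1 and 4, $c^p$ restricts to a nonzero multiple of a monomial on each string. On a band $B$ it restricts to $t^{\varphi_0}f_{p,B}(\lambda)$, where $f_{p,B}\neq0$ has degree at most $k=k_B(\theta)$. Apply the same lemmas at a point $t$ with the support of $\varphi_0$, at one with the support of $\varphi_0+k\gamma$, and at points with a prescribed $\lambda\in K^*$. They show that for general $p$ the polynomial $f_{p,B}$ has degree exactly $k$, and that its roots avoid $0$ and any prescribed finite set.

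Write $p=\bigoplus p_\nu$ according to the generic decomposition $\theta=\sum\theta_\nu$. Let $\lambda_0$ be a root of $f_{p,B}$. Then $k\ge1$, and the flow $2\varphi_0+\gamma$ is nowhere zero. So $B(\lambda_0)$ is stable, hence a brick.

Some $c^{p_\nu}$ vanishes at $B(\lambda_0)$. The weight $\theta_\nu$ is homogeneous, since the roots coming from rigid weights lie in a fixed finite set. As $c^{p_\nu}$ is not identically zero on the band, $B$ carries a flow of weight $\theta_\nu$. So $B(\lambda_0)$ is $\theta_\nu$-semistable, and Lemma 2 gives $B(\lambda_0)\cong V_{p_\nu}$. By the classification of modules, $p_\nu$ therefore determines both $B$ and $\lambda_0$.

The zero of $c^{p_\nu}(B(\lambda))$ at $\lambda_0$ is simple. Otherwise the Smith form would give a two-dimensional space of maps from $B(\lambda_0)$ to the band module with a Jordan block of size two. The identity of $B(\lambda_0)$ would then lift, and this indecomposable module would split.

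Thus the roots of the polynomials $f_{p,B}$, for the distinct bands $B$, come from distinct summands $p_\nu$. Each root moves with its summand, and the summands vary independently. So, up to scalars, the $f_{p,B}$ form a general tuple of polynomials of degrees $k_B(\theta)$. The products $f(\lambda_1)\cdots f(\lambda_m)$, for general $f$ of degree $k$, span the symmetric polynomials of degree at most $k$ in each variable. Hence the $c^p$ span $T_\theta$.

b) The count of roots shows that each $\delta_i$ belongs to one band $B_i$, that $k_{B_i}=k_i$ on $\Lambda$, and that $k_B=0$ on $\Lambda$ for the other bands. Comparing dimensions in $W_i=T_{\delta_i}$ gives $m_i=m_{B_i}$. We may use the basis
$$w_{ij}=t^{\psi_i}\sigma_j(\lambda_1,\dots,\lambda_{m_i})$$
of $W_i$, where $\psi_i\in\Phi_0$ and the $\lambda_l$ are the parameters of the copies of $B_i$. Each $\rho_\eta$ is, up to a scalar, a monomial in $K[\Phi_0]$. The products of one $\rho_\eta$ with powers of the $w_{i0}$ and $w_{im_i}$ are exactly the monomials of $K[\Phi_0]$. By Theorem A a),
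$$SI(Z)=K[\Phi_0]\,[\,w_{ij}:0<j<m_i\,]$$
is a polynomial ring in the indicated variables. ∎

Finally we recover matching equations of the kind used in [KW] and [CW]. Let $r_a$ be the number of edges over the arrow $a$. This is the generic rank of $a$ on $Z$. Put $d=\sum_a\binom{r_a+1}{2}$.

**Theorem D.** *For any string algebra and any component, $SI(Z)$ is isomorphic to the ring of a matching system. It is generated in degrees at most $2d$, with relations in degrees at most $4d$. For all components of the algebras $A(n)$ of [KW], the bounds are $d$ and $2d$.*

*Proof.* Number the copies of each band. Let $\Phi$ be the semigroup of flows whose restrictions to consecutive copies satisfy $\varphi^{(l)}-\varphi^{(l+1)}\in\mathbb N\gamma$. It is the product of $\Phi_0$ and the free semigroup on the exponents of $t^{\psi_i}\lambda_1\cdots\lambda_j$, $0<j<m_i$. By Theorem C, $SI(Z)\cong K[\Phi]$ as graded rings.

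For a vertex $v$ of $\Gamma$ and a side $\varepsilon$, put $h_\varepsilon(v)=\varphi(e)$ if an edge $e$ starts at $v$ on that side. Put $h_\varepsilon(v)=-\varphi(e)$ if $e$ ends there, and $h_\varepsilon(v)=0$ if there is no such edge. The flow condition reads
$$h_+(v)+h_-(v)=\theta_{\pi(v)}.\tag{4}$$

We claim that for edges $e,e'$ over the same arrow, $\varphi(e)-\varphi(e')$ does not change sign as $\varphi$ runs through $\Phi$. Walk simultaneously from $e$ and $e'$ through their heads. As long as the two walks read the same letters, (4) preserves the difference up to a sign independent of $\varphi$. Suppose that they diverge or stop, at vertices $v,v'$ on side $\varepsilon$. Then one of $h_\varepsilon(v),h_\varepsilon(v')$ is always non-negative and the other always non-positive, which proves the claim. If this never happens, $e$ and $e'$ are corresponding edges of copies of one band, and the claim follows from the definition of $\Phi$.

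So we can order the edges over each $a$ so that the values of every $\varphi\in\Phi$ form a partition $\kappa_{a,1}\ge\dots\ge\kappa_{a,r_a}$. Put $u_{a,j}=\kappa_{a,j}-\kappa_{a,j+1}$, with $\kappa_{a,r_a+1}=0$. The map $\varphi\mapsto u$ is additive and injective, and
$$\deg t^\varphi=\sum_{a,j}j\,u_{a,j}.\tag{5}$$

For the side $\varepsilon$ at $x\in Q_0$, with outgoing arrow $a$ and incoming arrow $b$, form the sequence of length $\beta_x$
$$H_{x,\varepsilon}=(\kappa_{a,1},\dots,\kappa_{a,r_a},0,\dots,0,-\kappa_{b,r_b},\dots,-\kappa_{b,1}),$$
omitting the entries of a missing arrow. It lists the numbers $h_\varepsilon(v)$, for $v$ over $x$, in decreasing order. By (4), the consecutive differences of $H_{x,+}$ equal those of $H_{x,-}$ in reverse order. Each difference is a sum of at most two variables. Each $u_{a,j}$ occurs at most once at the tail of $a$ and at most once at its head. So these equations form a matching system.

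Choose $\varphi\in\Phi$ for which $u$ has the largest possible support. Let $u'$ be any solution supported there. It defines partitions $\kappa'$, sequences $H'$ and a function $\varphi'$ on $\Gamma_1$. Entries which are equal in $H_{x,\varepsilon}$ remain equal in $H'_{x,\varepsilon}$.

If $h_+(v)$ is the $j$-th entry of $H_{x,+}$, then $h_-(v)$ equals the $j$-th entry from the end of $H_{x,-}$. The same therefore holds for $h'_\pm(v)$ and $H'$. By the equations, $h'_+(v)+h'_-(v)$ depends only on $x$, so $\varphi'$ is a flow. It lies in $\Phi$, because on edges over one arrow $\varphi(e)\ge\varphi(e')$ implies $\varphi'(e)\ge\varphi'(e')$.

Thus $\Phi$ is the semigroup of the matching system obtained by deleting the variables outside the support of $u$. Theorem B and (5) give the bounds $2d$ and $4d$.

The algebra $A(n)$ has arrows $a_i,b_i:i\to i-1$ and relations $a_ia_{i+1}=b_ib_{i+1}=0$. Put all $a_i$ on the side $+$ and all $b_i$ on the side $-$. Write the side $+$ on the left at even vertices and on the right at odd ones. The system is then oriented, and Theorem B gives the bounds $d$ and $2d$. ∎
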